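\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\kk{\Bbbk}
\newcommand\cZ{\mathcal Z}
\newcommand\cC{\mathcal C}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\m{\mathfrak m}
\newcommand\eps{\varepsilon}
\newcommand\RG{R\Gamma}
\newcommand\re{\operatorname{Re}}
\newcommand\SSup{\operatorname{SS}}
\newcommand\id{\operatorname{id}}
\newcommand\step[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Vanishing cycles of almost closed 1-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every almost closed 1-form has a $C^1$ potential, Milnor fibres,
and a perverse sheaf of vanishing cycles, although its zero scheme need not be
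a critical locus. It follows that every complex scheme with an oriented
symmetric obstruction theory carries a canonical self-dual perverse sheaf whose
Euler characteristic is the Behrend function. No derived or d-critical structure
is required. This answers questions of Behrend and Joyce--Song.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $\omega$ be a holomorphic 1-form on a complex manifold $V$ of dimension $n$,
with zero scheme $\cZ$ and ideal $I$. The form is \emph{almost closed} if
$d\omega\in I\,\Omega^2_V$. Such forms are the local models for all symmetric
obstruction theories \cite{Be,BF}. The basic example is $\omega=d\Phi$ with
$\Phi$ holomorphic. Then $\cZ$ carries a perverse sheaf of vanishing cycles, and
the Behrend function of $\cZ$ is computed by the Milnor fibres $F_p$ of $\Phi$:
\begin{equation}\label{nu}
\nu_{\cZ}(p)=(-1)^n\big(1-\chi(F_p)\big).
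\end{equation}

Behrend and Fantechi asked whether $\cZ$ is always locally a critical locus, which
would extend both the sheaf and the formula to every symmetric obstruction
theory. Pandharipande and Thomas \cite{PT} found a counterexample. It remained
unclear whether the sheaf and the formula exist nonetheless. In the introduction
to \cite{Be}, Behrend raised the problem of constructing a perverse sheaf whose
characteristic cycle is the obstruction cone, and asked whether it would depend
on the obstruction theory. Joyce and Song \cite[Question 4.18]{JS} asked for a
natural perverse sheaf with Euler characteristic $\nu_\cZ$ on the zero scheme of
any almost closed 1-form. Even local existence is not formal, since an effective
conic Lagrangian cycle need not come from a perverse sheaf.\footnote{Take the
conormal variety of the cone over a smooth plane cubic. A perverse sheaf with
this cycle would be the intersection complex of a rank one local system. Its Euler
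characteristic at the vertex would be $-1$ or $0$, whereas the Euler obstruction
there is $-3$.}

We will construct these sheaves in complete generality. For every almost closed
$\omega$ we prove the following.
\begin{itemize}
\item There is a $C^1$ function $\Phi\colon V\to\C$, vanishing on $\cZ$, with
$$
d\Phi-\omega=o(|\omega|)\quad\text{along }\cZ .
$$
Near $\cZ$ it is unique up to homeomorphism (Theorem \ref{potential}).
\item The function $\Phi$ has a Milnor fibration at each point of $\cZ$, and
\eqref{nu} holds (Theorems \ref{milnor} and \ref{perverse}).
\item The vanishing cycles of $\Phi$ form a perverse sheaf $P_\omega$ which depends
only on $\omega$. Its characteristic cycle is the normal cone of $\cZ$ in $V$
(Theorem \ref{perverse}).
\end{itemize}
Our main result, Theorem \ref{main}, glues the sheaves $P_\omega$. \emph{Every
complex scheme $X$ with a symmetric obstruction theory $E$ and a square root of
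$\det E$ carries a canonical Verdier self-dual perverse sheaf $P_X$ with pointwise
Euler characteristic $\nu_X$.} For projective $X$ we obtain a cohomology theory
satisfying Poincar\'e duality, with
$$
\sum_i(-1)^i\dim\mathbb H^i(X,P_X)=\deg\,[X]^{\mathrm{vir}} .
$$
Locally $P_X$ depends only on the scheme $X$, but globally it depends on $E$.

The function $\Phi$ comes from integrating $\omega$ along a Lipschitz contraction
of a small ball which does not increase $|\omega|$ by more than a constant factor.
The main difficulty is perversity, since $\Phi$ is not holomorphic and we have no
general bound on its second derivatives. We use o-minimality to recover such a
bound exactly where Morse theory needs it.
\medskip

Such a sheaf was previously constructed under hypotheses which make $X$ locally a
critical locus. Brav, Bussi, Dupont, Joyce and Szendr\H oi \cite{BBDJS} treated
oriented d-critical loci \cite{Jo}. By \cite{BBJ} these include the truncations
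of oriented $(-1)$-shifted symplectic derived schemes \cite{PTVV}. Kiem and Li
\cite{KL} gave an independent construction for moduli of sheaves. Our gluing
follows the pattern of \cite{BBDJS}: stabilise by squares, and cancel the signs
of automorphisms against the orientation. The contraction comes from a theorem of
Valette \cite{V2}, who used such contractions to prove Poincar\'e lemmas on
singular sets \cite{V1}. For exact forms, the description of the characteristic
cycle is classical \cite{Gi}, as is the counting of vanishing cycles by
Morsification.
\medskip

\noindent\textbf{Conventions.}
We use the analytic topology and the notation of \cite{KS}. Coefficients are in
$\kk$, which is $\mathbb Z$ or a field. We write $\cG_Y$ for the restriction of a
complex $\cG$ to a locally closed set $Y$, extended by zero, and $\SSup$ for
microsupport. Real and complex covectors are identified by taking real parts, so
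$du-\omega$ makes sense for a real function $u$. Norms refer to a Hermitian
metric, Euclidean in local arguments. The letter $c$ denotes positive constants.
\emph{Definable} refers to the o-minimal structure $\R_{\mathrm{an,exp}}$; see
\cite{vdDM} for the facts we use.

\section{Construction of the potential}\label{Spot}

Call a holomorphic 1-form $\omega$ \emph{tame} if locally
$$
|d\omega|\le c\,|\omega|.
$$
Almost closed forms are tame. The weaker condition has the advantage of surviving
restriction to a transverse slice. Until Section \ref{Schart} we assume only that
$\omega$ is tame.

A quantity is $o(|\omega|)$ \emph{along} $\cZ$ if, for each $\eps>0$, it is at most
$\eps|\omega|$ on a neighbourhood of $\cZ$. A \emph{$C^1$ potential} for $\omega$
is a complex valued $C^1$ function $\Phi$ which vanishes on $\cZ$ and satisfies
$d\Phi-\omega=o(|\omega|)$ along $\cZ$.

\begin{thm}\label{potential}
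Every tame 1-form has a $C^1$ potential which is $C^\infty$ on $V\setminus\cZ$. For
any two such potentials $\Phi_0,\Phi_1$ there is a homeomorphism $h$ between
neighbourhoods of $\cZ$, fixing $\cZ$ pointwise, with $\Phi_1\circ h=\Phi_0$.
\end{thm}

We start with coordinates centred at a point $0\in\cZ$. We will use the following
part of Valette's Lipschitz conic structure theorem \cite{V2}, as stated in
\cite{VV}. Let $X\subset\R^N$ be a subanalytic set containing $0$, not necessarily
closed. For small $\eps$ there is a Lipschitz subanalytic homeomorphism $H$ from the
cone over $X\cap\{|x|=\eps\}$ onto $X\cap\{|x|\le\eps\}$ which preserves $|x|$, and
for which
$$
r_s(x)=H\big(sH^{-1}(x)\big),\qquad 0\le s\le1,
$$
is Lipschitz in $(s,x)$. In particular $|r_s(x)|=s|x|$ and
$|\partial_sr_s(x)|\le c|x|$.

\begin{lemma}\label{retract}
On a small closed ball $B$ about $0$ there is a Lipschitz subanalytic map
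$\rho\colon[0,1]\times B\to B$ with $\rho_1=\id$ and
$$
|\rho_s(x)|=s|x|,\qquad |\partial_s\rho_s(x)|\le c|x|,\qquad
|\omega(\rho_s(x))|\le c\,|\omega(x)| .
$$
\end{lemma}

\begin{proof}
If $\omega=0$ take $\rho_s(x)=sx$. Otherwise $\cZ$ is nowhere dense. Apply Valette's
theorem to $X=\{0\}\cup X_0\cup X_1\subset\C^n\times\R$, where
$$
X_0=\{(x,0):x\notin\cZ\},\qquad X_1=\{(x,|\omega(x)|):x\notin\cZ\}.
$$
Both $X_i$ are open and closed in $X\setminus\{0\}$, so both are preserved by $r_s$ for
$s>0$. Extend $r$ to the closure of $X$ by continuity, and write
$$
r_s(x,0)=(\rho_s(x),0),\qquad r_s(x,|\omega(x)|)=(x',|\omega(x')|).
$$
Since $r$ is Lipschitz, $|x'-\rho_s(x)|$ and $|\omega(x')|$ are at most $c|\omega(x)|$.
Since $\omega$ is Lipschitz, the last inequality of the lemma follows.
\end{proof}

Let $\psi$ be a Lipschitz function with $\psi(0)=0$, satisfying
$|d\psi|\le\eps|\omega|$ almost everywhere on a smaller ball about $0$. Integrating
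along $\rho$ gives, on that ball,
\begin{equation}\label{small}
|\psi(x)|\le c\,\eps\,|x|\,|\omega(x)|,
\end{equation}
with $c$ independent of $\eps$ and of the ball. Applying this at every point of
$\cZ$, we find
\begin{equation}\label{little}
\psi|_\cZ=0,\ \ d\psi=O(|\omega|)\quad\Longrightarrow\quad
\psi=o(|\omega|)\text{ along }\cZ .
\end{equation}
Now define
$$
\varphi(x)=\int_0^1\big\langle\omega(\rho_s(x)),\partial_s\rho_s(x)\big\rangle\,ds .
$$

\begin{lemma}\label{phi}
The function $\varphi$ is Lipschitz and definable, vanishes on $\cZ$, and is smooth
away from a nowhere dense definable set. For any Lipschitz path $\gamma$ in $B$,
\begin{equation}\label{stokes}
\Big|\varphi(\gamma(1))-\varphi(\gamma(0))-\int_\gamma\omega\,\Big|
\le c\int_\gamma|x|\,|\omega|\,|dx| .
\end{equation}
In particular $|d\varphi-\omega|\le c|x||\omega|$ wherever $\varphi$ is
differentiable.
\end{lemma}

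\begin{proof}
By Stokes' theorem for the Lipschitz map $(s,t)\mapsto\rho_s(\gamma(t))$, the left
side of \eqref{stokes} is the absolute value of the integral of the pullback of
$d\omega$ over the unit square. By tameness and Lemma \ref{retract}, the integrand is
at most $c\,|\omega(\gamma)|\,|\gamma|\,|\gamma'|$. This proves \eqref{stokes}, so
$\varphi$ is Lipschitz. It vanishes on $\cZ$ because $\rho_s$ preserves $\cZ$.

Parametric integrals of bounded globally subanalytic functions over $[0,1]$ are
polynomials in globally subanalytic functions and their logarithms \cite{CLR},
\cite[Theorem 1.3]{CM}. The remaining claims follow.
\end{proof}

We need two ways of modifying functions.

\step{Smoothing.}
On the complement of $\cZ$, mollify $\varphi$ at locally small scales and patch by a
partition of unity. We obtain a smooth $\tilde\varphi$ with
\begin{equation}\label{tilde}
|\tilde\varphi-\varphi|\le|\omega|^2,\qquad
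|d\tilde\varphi-\omega|\le c\,|x|\,|\omega| .
\end{equation}
Its extension by zero to $\cZ$ is $C^1$. If $\varphi$ is already smooth near a closed
subset of $B\setminus\cZ$, we can take $\tilde\varphi=\varphi$ near that subset.

\step{Cutting off.}
Let $\psi$ be a real $C^1$ function on an open set $O$, vanishing on $\cZ$, with
$|d\psi|\le\eps|\omega|$. Let $K\subset O\cap\cZ$ be compact. Then there is a $C^1$
function $\psi'$ with compact support in $O$, vanishing on $\cZ$, such that
\begin{equation}\label{cut}
\psi'=\psi\text{ near }K,\qquad|\psi'|\le\eps,\qquad|d\psi'|\le2\eps|\omega| .
\end{equation}
Indeed, put $\psi'=\chi\cdot\tau(\psi)$. Here $\chi$ is a cutoff function equal to $1$
near $K$, and $\tau$ is smooth with $\tau(s)=s$ near $0$, $0\le\tau'\le1$ and
$|\tau|\le a$. We must arrange $|\tau(\psi)\,d\chi|\le\eps|\omega|$. By \eqref{little}
this holds on a neighbourhood of $\cZ$ independent of $a$. On the rest of the support
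of $\chi$ it holds for small $a$, as $|\omega|$ is bounded below there. If $\psi$ is
smooth off $\cZ$, so is $\psi'$.

\begin{proof}[Proof of Theorem \ref{potential}]
By \eqref{tilde}, for each $k$ we can cover $\cZ$ by balls carrying $C^1$ functions
$\varphi_i$, vanishing on $\cZ$, with $|d\varphi_i-\omega|\le2^{-k-1}|\omega|$. Patch
them by a partition of unity $\chi_i$. The extra term $\sum\varphi_i\,d\chi_i$ is
$o(|\omega|)$ by \eqref{little}. So we obtain $\Phi^k$ with
$|d\Phi^k-\omega|\le2^{-k}|\omega|$ near $\cZ$.

Fix a compact $K\subset\cZ$. Apply \eqref{cut} to the real and imaginary parts of
$\Phi^{k+1}-\Phi^k$ to get $\psi^k$, with $|\psi^k|\le c2^{-k}$ and
$|d\psi^k|\le c2^{-k}|\omega|$. The series $\Phi^1+\sum_k\psi^k$ converges locally in
$C^1$. For each $l$ it equals $\Phi^l+\sum_{k\ge l}\psi^k$ near $K$, so it satisfies
the required estimate at each point of $K$. Thus $C^1$ potentials exist locally.
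Another partition of unity gives a global one. We then smooth it off $\cZ$, changing
the function and its derivative by at most $|\omega|^2$.

For uniqueness we use the vector field method of Kuo \cite{Kuo}. Put
$\Phi_t=(1-t)\Phi_0+t\Phi_1$. Near $\cZ$ but off it, $d\Phi_t\colon TV\to\C$ has a
smooth right inverse $R_t$ of norm at most $c/|\omega|$. Extend the vector field
$v_t=R_t(\Phi_0-\Phi_1)$ by zero to $\cZ$. By \eqref{small}, each $q\in\cZ$ has a
neighbourhood on which $|v_t(x)|\le c|x-q|$. So $v_t$ is continuous, and by Gronwall's
inequality no trajectory can enter or leave $\cZ$. Trajectories are therefore unique,
and the flow is continuous and defined for $0\le t\le 1$ near $\cZ$. The value of
$\Phi_t$ is constant along trajectories, so the time 1 map is the required $h$.
\end{proof}

\section{Vanishing cycles}\label{Svan}

As $\delta\to0$, the graphs of $\omega/\delta$ specialise to the normal cone
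$$
\cC=C_{\cZ/V}\subset T^*V
$$
by \cite[Remark 5.1.1]{Fu}. It has pure dimension $n$. Its fibre $\cC_p$ at $p\in\cZ$
consists of the limits of vectors $\lambda_i\omega(x_i)$ with $x_i\to p$ and
$\lambda_i\in\C$. For almost closed forms the next lemma is due to Behrend \cite{Be}.

\begin{lemma}\label{lag}
The cone $\cC$ is Lagrangian.
\end{lemma}

\begin{proof}
We may assume $\cZ$ is nowhere dense. Work at a general point of an exceptional
divisor $\{s=0\}$ of the normalised blow-up of $I$. There $\omega$ pulls back to
$s^k\eta$, where $k\ge1$ and $\eta=\sum\eta_i\,dx_i$ with the $\eta_i$ having no common
zero. By tameness $d(s^k\eta)$ is divisible by $s^k$, so $ds\wedge\eta$ is divisible by
$s$. Hence $\eta$ restricts to zero on the divisor. This says that the tautological
1-form of $T^*V$ vanishes on the corresponding component of $\cC$.
\end{proof}

So $\cZ$ has a complex analytic Whitney stratification with
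\begin{equation}\label{cycle}
\cC\subset\bigcup_ST^*_SV,\qquad[\cC]=\sum_Sm_S\,\big[\,\overline{T^*_SV}\,\big],
\qquad m_S\ge0 .
\end{equation}
By definition \cite{Be}, the Behrend function is the combination of Euler obstructions
\begin{equation}\label{eu}
\nu_\cZ=\sum_S(-1)^{\dim S}\,m_S\operatorname{Eu}_{\overline S}.
\end{equation}

For a real $C^1$ function $u$ on a manifold $M$, set
$$
\cF_u=\big(\RG_{\{u\ge0\}}\kk_M\big)_{\{u=0\}} .
$$
It vanishes wherever $du\ne0$. For a $C^1$ map $f\colon M\to\R^d$, let
$A_f\subset T^*M$ be the closure of the set of covectors pulled back from $\R^d$.

\begin{lemma}\label{micro}
\textup{(a)} For closed sets $D,D'\subset\R^d$, the microsupport of
$(\RG_{f^{-1}D}\kk_M)_{f^{-1}D'}$ lies in $A_f$.

\textup{(b)} Let $\cK$ be the constant sheaf on a closed submanifold, or on a closed
domain with smooth boundary from which some boundary components are removed. Suppose
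that over $\{u=0\}$ no nonzero conormal vector to the submanifold or boundary lies in
$A_u$. Then
$$
\RG_{\{u\ge0\}}(\kk_M)\otimes\cK\longrightarrow\RG_{\{u\ge0\}}(\cK)
$$
is an isomorphism.
\end{lemma}

\begin{proof}
(a) Let $\Gamma\subset M\times\R^d$ be the graph of $f$. Our complex is the direct image
of $(\RG_{M\times D}\kk_\Gamma)_{M\times D'}$. The microsupport of $\kk_\Gamma$ is the
conormal bundle of $\Gamma$, which lies in $A_f\times T^*\R^d$. By
\cite[Corollary 6.4.5]{KS}, this bound is preserved by tensor product with, and
$R\mathcal Hom$ from, sheaves pulled back from $\R^d$. Now push forward, using
\cite[Proposition 5.4.4]{KS}.

(b) This is clear off $\{u=0\}$. Write $\cK=R\mathcal Hom(\cK',\kk_M)$ with $\cK'$ the
dual of $\cK$. Near $\{u=0\}$, part (a) and \cite[Proposition 5.4.14]{KS} identify the
left side with $R\mathcal Hom(\cK',\RG_{\{u\ge0\}}\kk_M)$, which is the right side.
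\end{proof}

\step{Families.}
Let $T\subset\R^k$ be open and convex. By a \emph{family} we mean a real $C^1$ function
$u(x,t)=u_t(x)$ defined near $\cZ\times T$ and vanishing there, such that
$$
|du_t|\ge c|\omega|\ \text{ locally},\qquad\partial_tu=o(|\omega|)\ \text{ along }
\cZ\times T .
$$
Then $\cF_u$ is supported on $\cZ\times T$, and over $\cZ\times T$ every covector of
$A_u$ has zero $dt$ component. By Lemma \ref{micro}(a) and
\cite[Propositions 5.4.5, 2.7.8]{KS}, $\cF_u$ is the pullback of a complex on $\cZ$. By
Lemma \ref{micro}(b), its restriction to $\cZ\times\{t\}$ is $\cF_{u_t}$. We obtain
transitive \emph{transport} isomorphisms
$$
\cF_{u_t}\cong\cF_{u_{t'}} .
$$
They are compatible with smooth changes of parameter space, and with families of
diffeomorphisms of $V$ fixing $\cZ$ pointwise.

Call a real $C^1$ function $u$ \emph{admissible} if it vanishes on $\cZ$ and
$|du-\omega|\le\frac12|\omega|$ near $\cZ$. The real part of a $C^1$ potential is
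admissible, for every metric. If the $u_i$ are admissible, the affine combinations
$\sum t_iu_i$ with $t$ near the standard simplex form a family, by \eqref{little}.
Segments then give canonical isomorphisms $\cF_{u_0}\cong\cF_{u_1}$, and triangles
show that these are transitive. We therefore define
$$
P_\omega=\cF_u[n],\qquad u\text{ admissible},
$$
regarded as a complex on $\cZ$. If $\omega=d\Phi$ with $\Phi$ holomorphic, this is the
usual perverse sheaf of vanishing cycles \cite[Exercise VIII.13]{KS}. Interpolating
linearly with a fixed admissible function also shows:
\begin{equation}\label{H}
\parbox{.82\textwidth}{If a family satisfies $|du_t-\omega|\le\frac12|\omega|$ near
$\cZ\times T$, its transport isomorphisms are the canonical ones.}
\end{equation}

Take $u=\re\Phi$ for a $C^1$ potential $\Phi$. Over $\cZ$, both $A_u$ and $A_\Phi$ lie
in $\cC$, because $d\Phi-\omega=o(|\omega|)$. So Lemma \ref{micro}(a) gives
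\begin{equation}\label{SS}
\SSup(P_\omega)\subset\cC .
\end{equation}
By Lemma \ref{lag} and \cite[Theorem 8.5.5]{KS}, $P_\omega$ is weakly
$\C$-constructible. We take the stratification fine enough for its cohomology to be
locally constant on strata.

\section{The Milnor fibre}\label{Smil}

Fix a $C^1$ potential $\Phi$ which is smooth off $\cZ$, and put $u=\re\Phi$. Choose
coordinates centred at $p\in\cZ$, and let $B$ be the closed ball of radius $r$.

\begin{thm}\label{milnor}
For $0<a\ll r\ll1$, the map $\Phi|_B$ is a smooth locally trivial fibration over
$\{0<|t|<a\}$. Its fibre $F_p$ satisfies
$$
\mathcal H^i(P_\omega)_p\cong\widetilde H^{\,i+n-1}(F_p,\kk).
$$
\end{thm}

Since $\Phi$ need not be definable, the transversality of small spheres requires an
argument.

\begin{lemma}\label{radius}
For small $x\ne0$, the covector $d|x|^2$ does not lie in $A_u$ if $u(x)=0$, and does not
lie in $A_\Phi$ if $\Phi(x)=0$.
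\end{lemma}

\begin{proof}
By \eqref{cycle} and Whitney's condition (b),
\begin{equation}\label{wb}
\langle\xi,x\rangle=o(|x||\xi|)\qquad\text{for }\xi\in\cC_x,\ x\to0 .
\end{equation}
This deals with the points of $\cZ$. For the others it suffices to prove
$$
\re\langle\omega(x),x\rangle=o(|x||\omega(x)|)\qquad\text{as }x\to0\text{ in }\{u=0\},
$$
and to apply this to both $\omega$ and $i\omega$.

Suppose not. Then for some $\eps>0$ there are zeros $x_i\to0$ of $u$ in the subanalytic
set
$$
W=\big\{x\notin\cZ:\ |\re\langle\omega(x),x\rangle|\ge\eps|x||\omega(x)|\big\}.
$$
By \eqref{wb}, near $0$ the closure of $W$ meets $\cZ$ only in $0$. So \L ojasiewicz's
inequality gives $|\omega|\ge|x|^N$ on $W$ near $0$, for some $N$.

Let $f=\re\varphi$, with $\varphi$ as in Lemma \ref{phi}. By \eqref{small} we have
$u-f=o(|x||\omega|)$ as $x\to0$, so $f(x_i)=o(|x_i||\omega(x_i)|)$. Curve selection gives
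a definable $C^1$ curve $\gamma(s)\in W$ with $|\gamma(s)|=s$ such that
$h(s)=f(\gamma(s))$ is $o(s|\omega(\gamma(s))|)$. Definability implies that $\gamma'$ has
a limit, so $\gamma'-\gamma/s\to0$. By \eqref{stokes}, for small $s$,
$$
|h'(s)|\ge\tfrac\eps2\,|\omega(\gamma(s))|\ge\tfrac\eps2\,s^N .
$$
Thus $h$ is strictly monotone, $h(0)=0$, and $|h(s)|\ge cs^{N+1}$. But also
$sh'/h\to+\infty$, which forces $h=O(s^k)$ for every $k$. This is a contradiction.
\end{proof}

We will use the microlocal Morse lemma \cite[5.4.19, 5.4.20]{KS} in the following form.
Let $h$ be a real $C^1$ function which is proper on the support of $\cG$. Suppose
$dh(x)\in\SSup(\cG)$ for only finitely many $x\in h^{-1}[\alpha,\beta]$, none at level
$\alpha$ or $\beta$. Then $\RG(\cG_{\{\alpha<h\le\beta\}})$ is an iterated extension of
the complexes $\RG_{\{h\ge h(x)\}}(\cG)_x$ at these points. Similarly, if
$d|x|^2\notin\SSup(\cG)$ on $B\setminus\{0\}$, the cohomology of $\cG$ on $B$ or on its
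interior equals the stalk $\cG_0$.

\begin{proof}[Proof of Theorem \ref{milnor}]
By Lemma \ref{radius} and compactness, $\Phi$ is a submersion on both $B$ and
$\partial B$ over a small punctured disc. Ehresmann's theorem gives the fibration. So
$\cL=R\Phi_*\kk_B$ is locally constant there, with stalk $\RG(F_p,\kk)$. Lemmas
\ref{micro}(a) and \ref{radius} and the Morse lemma give
$$
\cL_0=\RG\big(B,\kk_{\{\Phi=0\}}\big)=\kk,\qquad(\cF_u)_p=\RG(B,\cF_u).
$$
As $\cF_u$ is supported in $\{\Phi=0\}$, Lemma \ref{micro}(b) and proper base change give
$$
\RG(B,\cF_u)=\RG\big(\{\Phi=0\},\RG_{\{u\ge0\}}\kk_B\big)
=\big(\RG_{\{\re t\ge0\}}\cL\big)_0 .
$$
The last term is the homotopy fibre of $\kk\to\RG(F_p,\kk)$.
\end{proof}

In particular the stalks of $P_\omega$ are finitely generated, so $P_\omega$ is
constructible. We record a variant of the last computation.

\begin{lemma}\label{pair}
Let $v$ be smooth off $\cZ$ and satisfy the admissibility conditions throughout an open
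set $U$. Let $D\subset U$ be a compact domain with smooth boundary, and let $\cK$ be the
constant sheaf on $D$ with some boundary components removed. Suppose no nonzero conormal
to $\partial D$ over $\{v=0\}$ lies in $A_v$. Then for small $a>0$ the natural maps
$$
\cF_v\longleftarrow\big(\RG_{\{v\ge0\}}\kk\big)_{\{v\le a\}}\longrightarrow
\kk_{\{-a<v\le a\}}
$$
become isomorphisms on applying $\RG(U,\cK\otimes-)$.
\end{lemma}

\begin{proof}
The function $v$ is a submersion on $D$ and $\partial D$ over $0<|t|\le a$, so
$\cL=Rv_*\cK$ is locally constant there. By Lemma \ref{micro}(b) the maps become
$$
(\RG_{\{t\ge0\}}\cL)_0\longleftarrow\RG\big([-a,a],[-a,0);\cL\big)\longrightarrow
\RG\big([-a,a],\{-a\};\cL\big),
$$
which are isomorphisms.
\end{proof}

\section{Perversity}\label{Sperv}

\begin{thm}\label{perverse}
For every tame 1-form, $P_\omega$ is a perverse sheaf with characteristic cycle $[\cC]$.
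Its pointwise Euler characteristic is $\nu_\cZ$, and formula \eqref{nu} holds.
\end{thm}

Fix a stratum $S$, a point $p\in S$ and a normal slice $N$ through $p$. Call
$y\in T^*_pN\cong(T^*_SV)_p$ \emph{nondegenerate} if it is nonzero and not in the closure
of the conormal bundle of another stratum. We will find a nondegenerate $y_0$ for which,
with $g=-\re\langle y_0,x\rangle$,
\begin{equation}\label{goal}
\RG_{\{g\ge0\}}(\cF_u|_N)_p\cong\kk^{m_S}[-\dim N].
\end{equation}
(If $\dim N=0$ then $\omega=0$ near $p$, and \eqref{goal} with $g=0$ is trivial.) So the
normal Morse group of $P_\omega$ along $S$ is $\kk^{m_S}$, in degree $-\dim S$. By the
Morse theoretic criterion for perversity \cite[Theorem 10.3.12]{KS}, \cite{Sch}, the
complex $P_\omega$ is then perverse with characteristic cycle \eqref{cycle}. Kashiwara's
local index formula \cite{Gi,Sch} identifies its Euler characteristic with \eqref{eu},
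and \eqref{nu} follows from Theorem \ref{milnor}. It remains to prove \eqref{goal}.

\step{Step 1. Restriction to the slice.}
Take coordinates $(x',x'')$ with $S=\{x''=0\}$ and $N=\{x'=0\}$, and dual coordinates
$(\xi',\xi'')$. Let $\omega_N$ be the pullback of $\omega$ to $N$. Since
$\cC_p\subset T^*_SV$, no nonzero vector of $\cC_p$ is conormal to $N$. Hence
\begin{equation}\label{slice}
|\omega|\le c\,|\omega_N|\qquad\text{on $N$ near }p .
\end{equation}
So $\omega_N$ is tame, $\Phi|_N$ is a $C^1$ potential for it, and
$\cF_u|_N=\cF_{u|_N}$ near $p$ by Lemma \ref{micro}(b).

Let $y$ be nondegenerate. Near the point $e=(p;0,y)$ of $T^*V$ the cycle $[\cC]$ is
$m_S[T^*_SV]$, and $T^*_SV$ meets $\{x'=0,\ \xi''=y\}$ transversally at $e$. By
conservation of intersection numbers, the graph of $\omega/\delta$ meets this affine
subspace in $m_S$ points tending to $e$, counted with multiplicity. They correspond to
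solutions of
\begin{equation}\label{sol}
\omega_N(x)=\delta y,\qquad x\in N .
\end{equation}
Conversely, if solutions $x$ tend to $p$ as $\delta\to0$, then $\omega(x)/\delta$ is
bounded by \eqref{slice}. It accumulates only in $\cC_p$, so it tends to $(0,y)$. Thus
exactly $m=m_S$ solutions of \eqref{sol} tend to $p$, counted with multiplicity.

For the rest of the proof we replace $(V,\omega)$ by $(N,\omega_N)$. So now $p=0$ and
$n=\dim N$, and $\cZ$, $\cC$ and $\varphi$ refer to $\omega_N$. Let $U$ be a small open
ball on which $|du-\omega|\le\frac14|\omega|$. The components of $\cC$ other than
$T^*_0V$ meet $T^*_0V$ in a proper analytic subset. So we can choose a closed ball $Y$ of
nondegenerate covectors, and a closed ball $B_0\subset U$ about $0$, with
\begin{equation}\label{Y}
Y\cap\cC_x=\emptyset\qquad\text{for all }x\in B_0\setminus\{0\}.
\end{equation}
It follows that the points $x\in B_0$ with $\omega(x)\in\delta Y$ tend uniformly to $0$ as
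$\delta\to0$.

\step{Step 2. Second derivatives.}
Any definable subset of $Y\times(0,\delta_0]$ either contains or misses some smaller box
$Y'\times(0,\delta']$, with $Y'$ a closed ball. Indeed, its boundary has dimension at
most $\dim_\R Y$. The closure of this boundary therefore meets $Y\times\{0\}$ in a set of
smaller dimension, and a suitable box avoids the boundary. We use this repeatedly,
shrinking $Y$ and $\delta_0$ each time.

Let $f=\re\varphi$. Let $\Sigma$ be the union of the critical set of the map
$\omega\colon B_0\to\C^n$ and the set where $f$ is not smooth. The definable set
$\omega(\Sigma)$ has empty interior, so we may assume it contains no $\delta y$ with
$(y,\delta)$ in our box. The solutions in $B_0$ of $\omega(x)=\delta y$ then form a
covering space of the box, of degree $m$ by Step 1. They are given by smooth definable
functions $x_1(y,\delta),\ldots,x_m(y,\delta)$. Define $e_j$ by
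\begin{equation}\label{ej}
df\big(x_j(y,\delta)\big)=\delta\,\big(y+e_j(y,\delta)\big).
\end{equation}
The $e_j$ are smooth and definable. By Lemma \ref{phi}, $|e_j|\le c|x_j|$, so $e_j\to0$
uniformly as $\delta\to0$.

Fix $\eps>0$, and consider the set where a given partial derivative in $y$ of a given
real component of $\pm e_j$ exceeds $\eps$. By the mean value theorem it contains no box,
so it misses one. After finitely many shrinkings we have
\begin{equation}\label{half}
\|\partial_ye_j\|\le\tfrac12\qquad\text{on }Y\times(0,\delta_0].
\end{equation}
Let $y_0$ be the centre of $Y$. By the contraction principle, for small $\delta$ and each
$j$, there is exactly one $y\in Y$ with
\begin{equation}\label{fix}
y+e_j(y,\delta)=y_0 .
\end{equation}

\step{Step 3. Choice of functions.}
Let $g$ be a smooth function on $U$, tending to $+\infty$ at the boundary and equal to
$-\re\langle y_0,x\rangle$ on $B_0$. Add to it a general multiple of a bounded smooth
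function vanishing exactly on $B_0$. By Sard's theorem we can thus assume that $0$ is a
regular value of $g$ on each stratum of $\cZ\setminus B_0$. Together with \eqref{Y} and
compactness, this shows that for small $\eta>0$,
\begin{equation}\label{gC}
dg(x)\notin\cC\qquad\text{for }x\in D\setminus\{0\},\quad\text{where }D=\{|g|\le\eta\}.
\end{equation}

Smooth $f$ as in \eqref{tilde}, leaving it unchanged near the points $x_j(y,\delta)$, which
form a closed subset of $B_0\setminus\cZ$. Call the result $\tilde f$. Given $\eps>0$, we
have $|d(\tilde f-u)|\le\eps|\omega|$ on some open ball $O\subset B_0$ about $0$. Apply
\eqref{cut} to $\tilde f-u$ with $K=\{0\}$, and add the result to $u$. For small $\eps$ we
obtain a function $v$ which is admissible throughout $U$, smooth off $\cZ$, equal to
$\tilde f$ near $0$, and equal to $u$ outside a compact subset of $O$.

Over $\cZ\setminus O$ we have $A_v\subset\cC$. Over $x\in\cZ\cap O$, each $\xi\in A_v$ lies
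within $3\eps|\xi|$ of $\cC_x$. So for small $\eps$, \eqref{Y} and \eqref{gC} give
\begin{equation}\label{gA}
dg(x)\notin A_v\qquad\text{for }x\in(\cZ\cap D)\setminus\{0\}.
\end{equation}
Finally, decrease $\eta$ so that $\pm\eta$ are regular values of $g$ both on $U$ and on the
smooth hypersurface $\{v=0\}\setminus\cZ$. Then $dg\notin A_v$ on $\partial D\cap\{v=0\}$.
By compactness, for small $a>0$,
\begin{equation}\label{bdry}
dg\notin A_v\qquad\text{on }\partial D\cap\{|v|\le2a\}.
\end{equation}

\step{Step 4. Morsification.}
Put $\cK=\kk_{\{-\eta<g\le\eta\}}$ and $h=v+\delta g$, with $0<\delta\ll a$. We have
\begin{equation}\label{chain}
\RG_{\{g\ge0\}}(\cF_v)_0\cong\RG(\cK\otimes\cF_v)\cong\RG\big(\cK_{\{-a<v\le a\}}\big)
\cong\RG\big(\cK_{\{-a<h\le a\}}\big).
\end{equation}
The first isomorphism is the Morse lemma, by \eqref{SS} and \eqref{gC}. The second is Lemma
\ref{pair}. The third comes from an isotopy, as $\pm a$ are regular values of $v$ on $D$
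and on $\partial D$.

We apply the Morse lemma to $h$ and $\cK$. Along both parts $g=\pm\eta$ of $\partial D$,
the microsupport of $\cK$ is the ray $\R_{\le0}\,dg$. If $dh=-\lambda\,dg$ with
$\lambda\ge0$, then $dv=-(\lambda+\delta)\,dg$, so $dg\in A_v$. By \eqref{bdry}, the
boundary therefore makes no contribution.

In the interior we must solve $dv=-\delta\,dg$. Any accumulation point of solutions as
$\delta\to0$ lies in $\cZ$ and has $dg\in A_v$, so it is $0$ by \eqref{gA}. For small
$\delta$ the equation thus reads $d\tilde f(x)=\delta y_0$, with $x$ near $0$. By
\eqref{tilde} this forces $\omega(x)\in\delta Y$, so $x=x_j(y,\delta)$ for some $j$ and $y$,
and the equation becomes \eqref{fix}. Hence $h$ has exactly $m$ critical points in $D$.
Their critical values tend to $0$ with $\delta$, and so lie in $(-a,a)$.

\step{Step 5. The index.}
Near each critical point $h=f+\delta g$ is smooth and $g$ is linear. Identify covectors
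with vectors by the Euclidean metric, and let $J$ be multiplication by $i$. By \eqref{ej},
the Hessian of $h$ is the real symmetric matrix
$$
Q=(1+K)L .
$$
Here $K=\partial_ye_j$ has norm at most $\frac12$ by \eqref{half}, and $L$ is the derivative
of $\omega$. The matrix $L$ is invertible by Step 2. As $\omega$ is holomorphic and our
identification is antilinear, $LJ=-JL$. Therefore
$$
JQJ=(1-JKJ)L .
$$
The symmetric matrices $(1-t)Q+tJQJ=\big(1+(1-t)K-tJKJ\big)L$ are invertible for
$0\le t\le1$, so $Q$ and $JQJ$ have the same signature. But $JQJ=-J^{\mathsf T}QJ$ has
signature opposite to that of $Q$. So $Q$ is nondegenerate of index $n$.

Each critical point thus contributes $\kk[-n]$, and \eqref{chain} is $\kk^m[-n]$. Since
$\cF_v\cong\cF_u$, this proves \eqref{goal} and Theorem \ref{perverse}. \qed
\medskip

By perversity, $\widetilde H^i(F_p)$ vanishes unless $n-1-\dim_p\cZ\le i\le n-1$, just as for
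a holomorphic function. At an isolated zero, such as those of \cite{PT},
$\widetilde H^{n-1}(F_p)$ is free of rank equal to the length of $\cZ$.

\step{Monodromy and duality.}
By \eqref{little}, the functions $\re(e^{i\tau}\Phi)$ with $\tau\in\R$ form a family.
Transport from $\tau=0$ to $\tau=2\pi$ defines the \emph{monodromy} automorphism $T_\omega$
of $P_\omega$. Transport to $\tau=\pi$ identifies $\cF_u$ with $\cF_{-u}$. Both maps are
independent of $\Phi$, because affine combinations of $C^1$ potentials are again $C^1$
potentials. There is also a pairing
\begin{equation}\label{pairing}
\cF_u\otimes\cF_{-u}=\RG_{\{u\ge0\}}\kk\otimes\RG_{\{u\le0\}}\kk\longrightarrow\kk_V .
\end{equation}
It is defined in families, so it commutes with transport. Together these give a canonical
map $\sigma_\omega\colon P_\omega\to\mathbb DP_\omega$ to the Verdier dual.

\begin{prop}\label{dual}
The map $\sigma_\omega$ is an isomorphism.
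\end{prop}

\begin{proof}
Let $B$ be a small closed ball about $p\in\cZ$, with interior $B^\circ$. On stalks at $p$ we
must show that the pairing of $\RG(B,\cF_u)$ with $\RG_c(B^\circ,\cF_{-u})$ is perfect. Put
$W=B\cap\{|u|\le a\}$, a compact oriented manifold with corners. Lemmas \ref{radius} and
\ref{pair} identify the two complexes with the relative cochains of the pairs
$$
\big(W,\ W\cap\{u=-a\}\big)\qquad\text{and}\qquad
\big(W,\ W\cap(\partial B\cup\{u=a\})\big).
$$
The maps of Lemma \ref{pair} carry \eqref{pairing} to the cup product, which is perfect by
Lefschetz duality.
\end{proof}

\section{Changing the chart}\label{Schart}

From now on $\omega$ is almost closed. Its derivative along $\cZ$ is then a symmetric map
$H$. The complex
$$
E_\omega=\big[\,T_V|_\cZ\xrightarrow{\ H\ }\Omega_V|_\cZ\,\big]
$$
equals $E_\omega^\vee[1]$, and maps to the truncated cotangent complex
$[I/I^2\to\Omega_V|_\cZ]$ by $(\omega^\vee,1)$. This is the symmetric obstruction theory of
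$\omega$.

Let $X$ be a scheme locally of finite type over $\C$ with a symmetric obstruction theory
\cite{BF}. This is a perfect obstruction theory $E\to L_X$ together with an isomorphism
$\theta\colon E\to E^\vee[1]$ satisfying $\theta^\vee[1]=\theta$. A \emph{chart} is an
identification of an analytic open subset of $X$ with the zero scheme of an almost closed
form $(V,\omega)$, under which $E$ is locally isometric to $E_\omega$, compatibly with the
maps to the truncated cotangent complex.

At each $p\in X$ there is a \emph{minimal} chart, with $\dim V=\dim T_pX$. We recall the
argument from \cite[Proposition 3.14]{Be}. Embed $X$ minimally in $V$, and represent $E$ by a
complex $[E^{-1}\to E^0]$ of bundles whose differential vanishes at $p$. The map to $L_X$
identifies $E^0$ with $\Omega_V|_X$. A symmetric chain representative of $\theta$ identifies
$E^{-1}$ with $T_V|_X$ and makes the differential symmetric. The surjection $E^{-1}\to I/I^2$
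then lifts to the required $\omega$.

\step{Stabilisation.}
If $(V,\omega)$ is a chart, so is $(V\times\C,\ \omega^+=\omega+z\,dz)$. It has the $C^1$
potential $\Phi+z^2/2$. Write $z=a+ib$ and $q=(a^2-b^2)/2$. The set
$\{u\ge0\}\times\{b=0\}$ lies in $\{u+q\ge0\}$. So external product with the Thom class of
the line $\{b=0\}\subset\C$ gives a map
\begin{equation}\label{TS}
\cF_u[-1]\longrightarrow\cF_{u+q}\qquad\text{on }\cZ=\cZ\times\{0\}.
\end{equation}

\begin{lemma}\label{stab}
The map \eqref{TS} gives a canonical isomorphism $P_\omega\cong P_{\omega^+}$. The involution
$z\mapsto-z$ acts on $P_{\omega^+}$ as $-1$.
\end{lemma}

\begin{proof}
Compute stalks on boxes $O\times\{|a|,|b|<\eps\}$, with $O$ so small that $2u<\eps^2$ on $O$.
We must show that the inclusion
$$
\{u+q<0\}\subset\{u<0\text{ or }b\ne0\}
$$
is an isomorphism on cohomology. Both sets deformation retract onto their parts with $a=0$.
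Intersect these parts with the two open sets $\{u<0\text{ or }\pm b>0\}$. All the resulting
pieces project onto $O$ with open intervals as fibres, and the overlaps are
$\{u<0\}\times(-\eps,\eps)$ in both cases. Mayer--Vietoris proves the claim.

The map \eqref{TS} is defined in families, so it commutes with transport. The involution
changes the sign of the Thom class.
\end{proof}

\step{Equivalences.}
An \emph{equivalence} of charts is a local biholomorphism $G\colon V\to V'$ which is the
identity on the scheme $X$ and satisfies
$$
G^*\omega'\equiv\omega\pmod{I^2}.
$$
It pulls $C^1$ potentials back to $C^1$ potentials. It therefore induces an isomorphism
$P_{\omega'}\to P_\omega$, compatibly with composition, stabilisation, monodromy and duality.

\begin{lemma}\label{equiv}
Any two charts of the same dimension at $p$ are equivalent near $p$.
\end{lemma}

\begin{proof}
Two embeddings of the germ $(X,p)$ in manifolds of equal dimension are isomorphic, so we may
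take $V=V'$. Use coordinates, and regard 1-forms as column vectors. Represent an isometry
$E_\omega\to E_{\omega'}$ by a chain map $(\alpha,\beta)$. It commutes with the maps to
$[I/I^2\to\Omega_V|_X]$ up to a homotopy $\Omega_V|_X\to I/I^2$. Lift this homotopy through
the surjection $\omega'^\vee$, and use the lift to modify $(\alpha,\beta)$. We can thus assume
$$
\beta=1,\qquad\alpha^{\mathsf T}\omega'\equiv\omega\pmod{I^2}.
$$
Then $\alpha$ is invertible, since the chain map is a quasi-isomorphism.

The isometry condition says that $(\alpha,\alpha^{\mathsf T})$ is homotopic to the identity of
$E_\omega$. So for some matrix $h$ over $\mathcal O_X$,
$$
\alpha=1+hH,\qquad\alpha^{\mathsf T}=1+Hh .
$$
Transposing the first equation gives $Hh^{\mathsf T}=Hh$. Replacing $h$ by
$(h+h^{\mathsf T})/2$, we obtain
$$
\omega'\equiv(1+Hh)^{-1}\omega\pmod{I^2},\qquad h=h^{\mathsf T}.
$$

Lift $H$ and $h$ to symmetric matrices over $\mathcal O_V$. Choose a branch of $(1+s)^{-1/2}$
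on small discs around $0$ and the eigenvalues of $Hh(p)$, with value $1$ at $0$. Using the
holomorphic functional calculus, put
$$
\kappa(s)=\frac{(1+s)^{-1/2}-1}{s},\qquad\gamma=h\,\kappa(Hh)=\kappa(hH)\,h .
$$
Then $\gamma$ is symmetric and $(1+H\gamma)^2=(1+Hh)^{-1}$. The map $G(x)=x+\gamma\,\omega(x)$
is the identity on $X$. We have $dG^{\mathsf T}\equiv1+H\gamma$ modulo $I$, so $G$ is a local
biholomorphism. Also $\omega\circ G\equiv(1+H\gamma)\omega$ modulo $I^2$. Hence
$G^*\omega\equiv(1+H\gamma)^2\omega\equiv\omega'$ modulo $I^2$.
\end{proof}

\begin{lemma}\label{sign}
Let $G$ be an equivalence from a chart to itself, defined near $p$. Then $\det dG(p)=\pm1$,
and near $p$ the map $G$ acts on $P_\omega$ as multiplication by this sign.
\end{lemma}

\begin{proof}
Let $\m$ be the maximal ideal at $p=0$. Suppose first that $G_t$ is a smooth path of local
biholomorphisms, each the identity on $X$, with
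\begin{equation}\label{path}
|G_t^*\omega-\omega|\le c\,|x|\,|\omega| .
\end{equation}
Since $\partial_tG_t=O(|\omega|)$, the functions $u\circ G_t$ form a family. They are
admissible near $p$, so the $G_t$ all act on $P_\omega$ there. This family is the pullback of
the constant family $u$ by the diffeomorphisms $G_t$. By \eqref{H}, the action is therefore
independent of $t$.

By Lemma \ref{equiv} we may assume that our chart is a $k$-fold stabilisation of a minimal
one,
$$
\omega=\omega_0+\sum_{i=1}^kz_i\,dz_i,\qquad
H(0)=\begin{pmatrix}0&0\\0&1\end{pmatrix}.
$$
The derivative $dG(0)$ is the identity on $T_pX$ and preserves $H(0)$. So
$$
dG(0)=\begin{pmatrix}1&*\\0&R\end{pmatrix},\qquad R\in O(k,\C).
$$
The linear map $z\mapsto Rz$ preserves $\omega$. It acts on $P_\omega$ as $\det R$, by the
previous paragraph, the connectedness of $SO(k,\C)$, and Lemma \ref{stab}. Composing with its
inverse, we may assume $R=1$.

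Write $G=\id+w$, where $w$ has entries in $I$, and let $N=dw(0)$. Then $N^2=0$ and
$N^{\mathsf T}H(0)=0$. The maps $G_t=\id+tw$ are local biholomorphisms, and modulo $\m I$,
$$
G_t^*\omega\equiv(1+tN^{\mathsf T})\big(\omega+tH(0)w\big)
\equiv\omega+t\big(N^{\mathsf T}\omega+H(0)w\big).
$$
As $G_1^*\omega\equiv\omega$, the last bracket lies in $\m I$. So \eqref{path} holds, and $G$
acts as the identity.
\end{proof}

\section{Symmetric obstruction theories}\label{Sglue}

An \emph{orientation} of $E$ is a line bundle $L$ on $X_{\mathrm{red}}$ with an isomorphism
$L^{2}\cong\det E|_{X_{\mathrm{red}}}$. Orientations always exist locally.

An isometry of $E$ over $L_X$ acts trivially on $h^0$ of each derived fibre, which is
$T^*_pX$. It therefore acts trivially on $h^{-1}$, which is dual to $h^0$. So its determinant
is $1$ on $X_{\mathrm{red}}$. Each chart thus gives a well defined isomorphism
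$$
L^2\cong\det E_\omega=K_V^{2}\qquad\text{on }\cZ_{\mathrm{red}} .
$$
Its local square roots $L\cong K_V$ form a $\{\pm1\}$-torsor. Let $Q_\omega$ be the associated
rank one local system.

The identification $\det E_\omega=K_V^2$ involves a conventional sign depending only on
$\dim V$. We fix these signs inductively so that wedging with $dz$ identifies $Q_\omega$ with
$Q_{\omega^+}$. An equivalence $G$ induces the isometry
$(dG^{-1},dG^{\mathsf T})\colon E_{\omega'}\to E_\omega$. Its determinant is the square of
$G^*\colon K_{V'}\to K_V$, so $G$ identifies $Q_{\omega'}$ with $Q_\omega$. A self-equivalence
acts on $Q_\omega$ as $\det dG=\pm1$.

\begin{thm}\label{main}
Let $X$ be a scheme locally of finite type over $\C$ with an oriented symmetric obstruction
theory. There is a canonical perverse sheaf $P_X$ on $X$, with isomorphisms
$$
P_X|_\cZ\cong P_\omega\otimes Q_\omega
$$
for all charts $(V,\omega)$, compatible with equivalences and stabilisation. It has the
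following properties.
\begin{enumerate}
\item In each chart its characteristic cycle is the normal cone $[\cC]$. Its pointwise Euler
characteristic is the Behrend function $\nu_X$.
\item It has a monodromy automorphism and a Verdier self-duality $P_X\cong\mathbb DP_X$.
\item If $X$ is projective and $\kk$ is a field, then $\mathbb H^i(X,P_X)$ is dual to
$\mathbb H^{-i}(X,P_X)$, and
$$
\sum_i(-1)^i\dim\mathbb H^i(X,P_X)=\deg\,[X]^{\mathrm{vir}} .
$$
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{perverse} the complexes $P_\omega\otimes Q_\omega$ are perverse. Perverse
sheaves form a stack, so they and their morphisms can be glued locally.

Given two charts at a point, stabilise them to a common dimension and choose an equivalence by
Lemma \ref{equiv}. With Lemma \ref{stab}, this gives a local isomorphism
$$
P_{\omega'}\otimes Q_{\omega'}\cong P_\omega\otimes Q_\omega .
$$
Two choices of equivalence differ by a self-equivalence. By Lemma \ref{sign} this acts by the
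same sign on both tensor factors, so it acts trivially. Further stabilisation does not change
the isomorphism, since we may replace $G$ by $G\times\id$. The local isomorphisms are therefore
independent of all choices, and they glue over the overlap of the two charts. They satisfy the
cocycle condition because a composition of equivalences is an equivalence. This defines $P_X$,
and (1) follows from Theorem \ref{perverse}.

The maps $T_\omega$ and $\sigma_\omega$ commute with equivalences, and $Q_\omega$ is
canonically self-dual. For (2) it remains to consider stabilisation. The rotation
$z\mapsto e^{i\tau/2}z$ identifies the family $\re\big(e^{i\tau}(\Phi+z^2/2)\big)$ with the
family $\re(e^{i\tau}\Phi)+q$. Taking $\tau=2\pi$, Lemma \ref{stab} gives
$T_{\omega^+}=-T_\omega$. So the automorphisms $(-1)^{\dim V}T_\omega$ glue.

At $\tau=\pi$ the rotation carries the Thom class of $\{b=0\}$ to that of $\{a=0\}$, up to
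sign. The product of these two classes is the class of the origin of $\C$, up to sign. As
\eqref{pairing} is compatible with external products, $\sigma_{\omega^+}$ and $\sigma_\omega$
agree up to a sign depending only on $\dim V$. After multiplying each $\sigma_\omega$ by a
suitable such sign, they glue. The result is an isomorphism by Proposition \ref{dual}.

Finally, (3) follows from (1), (2) and Behrend's theorem
$\chi(X,\nu_X)=\deg[X]^{\mathrm{vir}}$ \cite{Be}.
\end{proof}

The construction commutes with local analytic isomorphisms. It therefore applies also to complex
analytic spaces and Deligne--Mumford stacks, giving (1) and (2) there. Without an orientation it
gives a perverse sheaf twisted by the gerbe of square roots of $\det E$.

The truncation of a $(-1)$-shifted symplectic derived scheme is covered by charts with
$\omega=df$ \cite{BBJ}. After stabilisation, any two of them are locally isomorphic as manifolds
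with function \cite{Jo}. The sheaf of \cite{BBDJS} is glued using these isomorphisms and the
Thom--Sebastiani map. Up to normalisations depending only on the dimension these are our gluing
maps, so Theorem \ref{main} extends that construction.

We turn to Behrend's question about the dependence on the obstruction theory.

\begin{prop}\label{local}
The isomorphism class of the germ of $P_X$ at $p$ depends only on the analytic germ $(X,p)$.
\end{prop}

\begin{proof}
Two symmetric obstruction theories have minimal charts $\omega,\omega'$ on the same $V$, with the
same ideal $I$. Let $\Phi,\Phi'$ be $C^1$ potentials for them. The coefficients of
$(1-\lambda)\omega+\lambda\omega'$ span $I/\m I$ for all but finitely many $\lambda\in\C$. Choose
a smooth path $\lambda(t)$ from $0$ to $1$ avoiding the exceptions. Along this path the forms
have norm uniformly comparable to $|\omega|$ near $p$. So by \eqref{little} the functions
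$\re\big((1-\lambda(t))\Phi+\lambda(t)\Phi'\big)$ form a family there, and transport gives
$P_\omega\cong P_{\omega'}$ near $p$.
\end{proof}

Globally $P_X$ does depend on $E$, already for exact forms. The functions $x^3$ and $tx^3$ on
$\C^*\times\C$ have the same critical scheme $\{x^2=0\}$. For $\kk=\C$ their vanishing cycles are
shifted rank two local systems on $\C^*$. The first is trivial, while the monodromy of the second
has the two primitive cube roots of unity as eigenvalues. No change of orientation can make them
isomorphic.

Our methods are topological. We do not know whether the monodromy $T_\omega$ is always
quasi-unipotent, or whether $P_\omega$ always underlies a mixed Hodge module.

\end{document}
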